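# The Marques–Neves stability conjecture and the stability of hyperbolic volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Marques and Neves conjectured that a three-sphere with scalar curvature at least 6, all of whose minimal surfaces have area at least $4\pi-\varepsilon$, is close to the round sphere. We show that the intrinsic flat formulation of the conjecture is false. We then prove that it becomes true, with no further hypothesis, after removing a region of boundary area $O(\varepsilon^2)$. The same method proves the corresponding stability theorem for the Hamilton–Perelman volume inequality on hyperbolic three-manifolds.

## 1. Introduction

Máximo and Stufflebeam [MS] proved that a two-sphere with $K\ge1$ whose shortest closed geodesic has length almost $2\pi$ is almost round. We treat the three-dimensional problem.

Let $\operatorname{MinA}(g)$ be the infimum of the areas of closed embedded minimal surfaces. Allowing immersed surfaces gives the same number [So]. A metric on $S^3$ with scalar curvature $R\ge6$ has $\operatorname{MinA}\le4\pi$, with equality only for the unit sphere [MN1, So].

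**Conjecture** (Marques–Neves; [Sor, Conjecture 9.1]). Metrics $g_j$ on $S^3$ with $R\ge6-o(1)$, $\operatorname{MinA}\ge4\pi-o(1)$, and bounded diameter and volume converge to the unit sphere in the volume preserving intrinsic flat sense.

Two special cases were known. Bamler and Máximo [BM] proved $C^0$ stability, for the min-max width, under the additional assumption of positive sectional curvature. Stufflebeam and Sweeney [SS] proved the conjecture for rotationally symmetric metrics. In the other direction, Sweeney [Sw] showed that MinA cannot be replaced by the width in the conjecture. Kazaras and Xu [KX] constructed badly behaved sequences, called drawstrings, for which MinA has some positive lower bound.

**Theorem A.** *For $\alpha,\eta\in(0,1]$ there are $\varepsilon_0>0$ and $C$ with the following property. Let $(N,h)$ be the unit three-sphere. Let $(M,g)$ be a Riemannian three-sphere with*
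$$R\ge6,\qquad \operatorname{MinA}(g)\ge4\pi-\varepsilon,\qquad 0<\varepsilon\le\varepsilon_0.$$

*(i) There are a finite union $Z\subset N$ of closed balls, of radii $r_i$, and a smooth embedding $\Phi:N\setminus Z\to M$ such that*
$$\sum r_i^{1+\alpha}\le C\varepsilon^{1+\alpha},\qquad |\Phi^*g-h|_h\le\eta .$$

*(ii) There is a compact connected smooth domain $\Omega\subset M$ with $|\partial\Omega|\le C\varepsilon^2$ and $|\operatorname{vol}\Omega-\operatorname{vol}N|\le\eta$. With its length metric, $\Omega$ is within $\eta$ of $(N,h)$ in both the Gromov–Hausdorff and the intrinsic flat distance.*

No diameter or volume bound is assumed. Part (ii) is stability in the sense in which Dong and Song [DS] proved it for the positive mass theorem. Part (i) says that the exceptional set has almost codimension two.

**Corollary B.** *For all $k,\eta>0$ there is $\varepsilon>0$ such that a three-sphere with $R\ge6$, $\operatorname{MinA}\ge4\pi-\varepsilon$ and $\operatorname{Ric}\ge-k$ is within Gromov–Hausdorff distance $\eta$ of the unit sphere. The same holds if $R\ge6$, $\operatorname{Ric}>0$, and the Simon–Smith width is at least $4\pi-\varepsilon$.*

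Without a Ricci bound, the excision is necessary.

**Theorem C.** *The conjecture is false as stated. There is a sequence satisfying its hypotheses with no subsequence converging to the unit sphere in the intrinsic flat or Gromov–Hausdorff sense.*

By the work of Hamilton and Perelman, a metric with $R\ge-6$ on a closed hyperbolic three-manifold has at least the hyperbolic volume. Mondal and Yau [MY] showed that almost equality gives $C^0$ closeness off a set of small volume. They left open whether the boundary area of that set can be made small.

**Theorem D.** *Let $(N,h)$ be a closed orientable hyperbolic three-manifold. Let $g$ be a metric on $M=N$ with $R\ge-6$ and $\operatorname{vol}(g)\le\operatorname{vol}(h)+\varepsilon$, where $0<\varepsilon\le\varepsilon_0$. Then (i) and (ii) hold, with $\varepsilon_0$ and $C$ depending on $\alpha,\eta$ and $N$.*

Say that $g$ *survives to time $T$* if every sufficiently accurate Ricci flow with surgery starting from $g$ is nonempty at time $T$. Theorem A follows at once from the next result.

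**Theorem E.** *(a) Every metric $g$ on $S^3$ survives to every time $T<\operatorname{MinA}(g)/16\pi$.*

*(b) The conclusions of Theorem A hold for every metric on $S^3$ with $R\ge6$ that survives to time $\frac14-\varepsilon$.*

Part (a) has no curvature hypothesis and is sharp for the round sphere.

**Method.** Marques and Neves showed that when $\operatorname{Ric}>0$, the width decreases at rate at most $16\pi$ under Ricci flow. In general a min-max surface can have many components, and the width is unbounded even when $R\ge6$ [Mo]. In §3 we introduce a width that is realized by a connected configuration and behaves well under surgery. Its definition is inspired by the tangles of graph theory [RS]. In §4 we find an almost round component at a definite positive time. In §5 we follow that component back to time zero, one scale at a time. Sections 6 and 7 finish the proofs.

## 2. Ricci flow with surgery

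We use Perelman's flow $(M(t),g(t))$ as constructed in [P2, KL], applied after rescaling $g$ to be normalized. Its accuracy $\delta(t)$ may be taken as small as we like, and constant on any given bounded interval. **We always choose $\delta$ last, depending on $g$.** At a surgery time, $M(t)$ denotes the post-surgery manifold. If $M=S^3$, all components of $M(t)$ are three-spheres. We use the following facts from [P2, §§4–7] and [KL].

**(F1)** Surgery times are discrete, and the Hamilton–Ivey pinching estimate holds. Surgery does not increase volume or decrease $\min R$. There is a positive nonincreasing function $r(t)$, independent of $\delta$, such that $|\nabla R|\le CR^{3/2}$ wherever $R\ge r(t)^{-2}$.

**(F2)** At a surgery time $T$, put $\Lambda=(\delta r(T))^{-2}$. Necks are cut at a scale $\ell\le\delta\Lambda^{-1/2}$, and each cut removes volume at least $\ell^3$. Moreover:

- $M(T)$ is the union of caps and a compact domain $W$, on which $g(t)\to g(T)$ smoothly as $t\uparrow T$.
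- Each component of $\partial W$ has a collar in $W$ that is $\delta$-close to a round cylinder of scalar curvature $\ell^{-2}$ and length $c\ell/\delta$.
- We have $R\ge c\ell^{-2}$ on the collars and caps. For $t<T$ close to $T$, we have $R\ge c\Lambda$ on $M(t)\setminus W$.
- The necks lie in disjoint horns. On the boundary of each horn, $R\le C\Lambda$. The horns are covered by necks of a fixed fine accuracy, so $|\nabla R|\le\frac18R^{3/2}$ on them.
- A closed component that stays smooth and has $\min R<c\Lambda$ is untouched.

**(F3)** ([P2, Corollary 6.8]; [KL, Corollary 81.3].) For $w>0$ there is $c=c(w)>0$ with the following property. Suppose that $r_0\le c\sqrt t$ and that all surgeries in $[t/2,t]$ have scale at most $cr_0$. Suppose that $B_{g(t)}(x,r_0)$ has sectional curvature at least $-r_0^{-2}$ and volume at least $wr_0^3$. Then $B_{g(t)}(x,r_0/4)\times[t-cr_0^2,t]$ is untouched by surgery, and $R\le c^{-1}r_0^{-2}$ there.

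We apply (F3) only with $r_0$ a fixed multiple of $\sqrt t$. The flow is smooth on an initial interval independent of $\delta$. Hence, for small $\delta$, the condition on surgery scales holds for all $t>0$.

**(F4)** If $M$ carries a hyperbolic metric $h$, then for large $t$ some component of $M(t)$ is diffeomorphic to $M$. On it, $g(t)/4t$ converges smoothly to $h$ modulo diffeomorphisms.

When $R_g\ge6\kappa$ with $\kappa=\pm1$, we write
$$\rho=\frac{6\kappa}{1-4\kappa t},\qquad E=\operatorname{Ric}-\frac\rho3g(t),\qquad S=R-\rho,\qquad \bar g(t)=\frac{g(t)}{1-4\kappa t}.$$
The standard evolution equations give
$$(\partial_t-\Delta)S=2|E|^2+\tfrac43\rho S,\qquad \partial_tE=\Delta_LE+\tfrac23\rho E,\qquad \partial_t\bar g=\frac{-2E}{1-4\kappa t},\tag{2.1}$$
where $\Delta_L$ is the Lichnerowicz Laplacian. In particular $S\ge0$. In dimension three we also have $|\mathrm{Rm}|\le C(|\rho|+|E|)$.

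## 3. A new width, and the proof of Theorem E(a)

Fix a metric $g$ on $S^3$, and let $P(A)$ denote the perimeter of a set $A$. Sets of finite perimeter, modulo null sets, form a group under symmetric difference $A+B$. We have $P(A+B)\le P(A)+P(B)$. For the distance $\operatorname{vol}(A+B)$, each sublevel set $\{P\le a\}$ is compact.

**Definition.** A *character of level $a$* is a map $\tau:\{P<a\}\to\mathbb Z_2$ such that

1. $\tau$ is continuous on $\{P\le a'\}$ for every $a'<a$;
2. $\tau(A+B)=\tau(A)+\tau(B)$ whenever $P(A)+P(B)<a$;
3. $\tau(S^3)=1$.

Let $\omega(g)$ be the supremum of the levels of characters. For a disjoint union of three-spheres take the maximum over the components, and put $\omega(\emptyset)=0$.

A set of small perimeter has almost zero or almost full volume. This dichotomy defines a character, so $\omega>0$. The sublevel sets of a Morse function join $\emptyset$ to $S^3$ with bounded perimeter, so $\omega<\infty$. If $g\le cg'$, then $\omega(g)\le c\,\omega(g')$. Thus $\omega$ is locally Lipschitz in $g$.

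**Lemma 3.1 (descent).** *Given $A$ and $\zeta>0$, there is a chain $A=A_0,\dots,A_n$ in $\{P\le P(A)\}$, with steps smaller than $\zeta$, ending at a local minimizer of $P$. In particular, $\partial A_n$ is a smooth embedded stable minimal surface, possibly empty. If $A$ is not a local minimizer, then $P(A_n)<P(A)$.*

*Proof.* The sets reachable by such chains form an open and closed subset of the compact space $\{P\le P(A)\}$. Minimize $P$ on this subset. ∎

Let $\mathcal Z^a$ be the space of mod 2 boundaries $\partial A$ with $P(A)<a$, with the $\mathbf F$-metric. A path in $\mathcal Z^a$ lifts to a continuous path of sets, uniquely up to complementation. We need two results of min-max theory.

**(M1)** (Marques–Montezuma–Neves [MMN, 3.3 and 3.5–3.8].) For a $C^\infty$-generic metric, which is in particular bumpy, and any $L>0$, there are $a<L<b$ arbitrarily close to $L$ with the following property. For $k=0,1$, the group $H_k(\mathcal Z^b,\mathcal Z^a;\mathbb Z_2)$ vanishes unless $L$ is the area of a possibly disconnected embedded minimal surface $\Gamma$ of index $k$. In that case $\Gamma$ is unique and the group is $\mathbb Z_2$. For $k=0$ it is generated by the point $\Gamma$. For $k=1$ it is generated by an arc $F_v(\Gamma)$, $v\in[-1,1]$, where the diffeomorphisms $F_v$ can be taken arbitrarily $C^1$-close to the identity.

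**(M2)** (Almgren–Pitts interpolation; see [ZZ, Lemma A.1] and [MN2, Appendix A].) Suppose $A_j\to A$ in $\{P\le b'\}$ and $b'<b$. Then for large $j$, the set $A_j$ is joined to $A$ by the lift of a path in $\mathcal Z^b$.

Call $\Gamma$ a *critical configuration* if it is either

- a connected closed embedded minimal surface of index at most one, or
- a pair of connected closed embedded stable minimal surfaces that intersect or coincide.

For a pair, areas and integrals are summed over the two surfaces.

**Proposition 3.2.** *If all closed embedded minimal surfaces of $(S^3,g)$ are nondegenerate, then $\omega(g)$ is the area of a critical configuration.*

*Proof.* It suffices to treat metrics as in (M1). Indeed, approximate $g$ by such metrics and apply Sharp's compactness theorem [Sh, Theorem A.6]. Convergence with multiplicity would produce a Jacobi field. So the convergence is smooth with multiplicity one, and the limit is again critical.

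Suppose that $L=\omega(g)$ is not the area of a critical configuration. Let $\mathcal S$ be the set of finite sums, with repetitions, of areas of connected stable embedded minimal surfaces. By [Sh], $\mathcal S$ is locally finite. Choose $a<L<b$ as in (M1), close to $L$, with $[a,b]\cap\mathcal S\subset\{L\}$. Let $\tau$ be a character of level $a$. We extend it to a character of level $b$, which is a contradiction.

*Step 1: a continuous extension.* Extend $\tau$ arbitrarily to $\{P<b\}$, subject to $\tau(S^3+A)=1+\tau(A)$. To each path in $\mathcal Z^b$, assign the sum of the values of $\tau$ at the two ends of a lift. This defines a relative 1-cocycle on $(\mathcal Z^b,\mathcal Z^a)$.

We claim that it vanishes on $H_1(\mathcal Z^b,\mathcal Z^a)$. If this group is nonzero, the surface $\Gamma$ in (M1) is disconnected, since it is not critical. Write its components as $\partial D_i$. Each has area less than $L$, so we may assume $P(F_v(D_i))<a$ for all $i$ and $v$. Then $\tau(F_v(D_i))$ does not depend on $v$. At $v=\pm1$ the total area is less than $a$, so
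$$\tau\Big(F_v\big(\textstyle\sum D_i\big)\Big)=\sum\tau(F_v(D_i)).$$
The values at $v=1$ and $v=-1$ therefore agree, which proves the claim.

Hence the cocycle is the coboundary of a function on $\mathcal Z^b$ that vanishes on $\mathcal Z^a$. After adding this function, our extension $\tau$ is constant along lifted paths.

Suppose there is a stable embedded minimal surface of area $L$. It is disconnected, and its components $\partial D_i$ have area less than $a$. By (M1), its path component in $\mathcal Z^b$ misses $\mathcal Z^a$. Adding a constant to $\tau$ on that path component, we arrange
$$\tau\big(\textstyle\sum D_i\big)=\sum\tau(D_i).\tag{3.1}$$
By (M2), $\tau$ is continuous, hence uniformly continuous, on $\{P\le b'\}$ for each $b'<b$.

*Step 2: additivity.* Let $P(A)+P(B)<b$. Apply Lemma 3.1 to $A$ and to $B$, with steps so small that $\tau(A)$, $\tau(B)$ and $\tau(A+B)$ do not change. Then split the resulting boundaries into components. This reduces additivity to proving (3.1) for any sets $D_1,\dots,D_n$ with connected stable minimal boundaries and $\sum P(D_i)<b$.

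If $\sum P(D_i)<a$, this is known. Otherwise $\sum P(D_i)=L$. If the boundaries are pairwise disjoint, (3.1) was arranged in Step 1.

So suppose $\partial D_1$ meets $\partial D_2$. This pair is critical, so $n\ge3$, and therefore $P(D_1)+P(D_2)<a$. Descend from $D_1+D_2$ in small steps to a local minimizer $G$. Then
$$P(G)<P(D_1)+P(D_2).$$
This is clear if the two boundaries coincide. If they do not, their union is not smooth, so $D_1+D_2$ is not a local minimizer.

Thus $P(G)+\sum_{i\ge3}P(D_i)$ is an element of $\mathcal S$ below $L$, and hence below $a$. It follows that
$$\tau\Big(\sum_iD_i\Big)=\tau\Big(G+\sum_{i\ge3}D_i\Big)=\tau(G)+\sum_{i\ge3}\tau(D_i).$$
Finally, $\tau(G)=\tau(D_1+D_2)=\tau(D_1)+\tau(D_2)$. ∎

Let $\Sigma$ be a connected minimal surface with genus $\gamma$ and unit normal $\mathbf n$, and put $Q=\operatorname{Ric}(\mathbf n,\mathbf n)+|\mathrm{II}|^2$. The Gauss equation gives
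$$\operatorname{tr}_\Sigma\operatorname{Ric}=2K_\Sigma+Q,\qquad R\le2K_\Sigma+2Q.$$
If $\Sigma$ is stable, then $\int Q\le0$. If it has index one, Hersch's argument gives $\int Q\le8\pi\lfloor(\gamma+3)/2\rfloor$ (see [MN1, Appendix A]). By Gauss–Bonnet, every critical configuration satisfies
$$\int_\Gamma\operatorname{tr}_\Gamma\operatorname{Ric}\le16\pi,\qquad\int_\Gamma R\le32\pi.\tag{3.2}$$
Approximating by bumpy metrics and using [Sh] again, we obtain for every metric
$$\omega(g)\ge\operatorname{MinA}(g),\qquad \omega(g)\min R\le32\pi.\tag{3.3}$$

The next lemma follows the method of White [Wh] and Marques–Neves–Song [MNS].

**Lemma 3.3.** *Let $g_s$, $s\in[0,1]$, be a smooth family of metrics on $S^3$. There are arbitrarily $C^\infty$-small functions $\varphi$ such that $\tilde g_s=e^{2\varphi}g_s$ has the following property. For almost every $s$ there is a critical configuration $\Gamma$ of $\tilde g_s$ with*
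$$\omega(\tilde g_s)=|\Gamma|,\qquad \frac d{ds}\omega(\tilde g_s)=\frac12\int_\Gamma\operatorname{tr}_\Gamma\partial_s\tilde g_s .$$

*Proof.* Let $\varphi$ range over a separable Banach space that is continuously and densely embedded in $C^\infty(S^3)$. Regard the mean curvature as a function of $(\varphi,s,\Sigma)$. Its linearization is surjective at its zeros, because the Jacobi operator is Fredholm and the variations $2\partial_{\mathbf n}\dot\varphi$ are dense.

By the Sard–Smale theorem, for generic $\varphi$ the pairs $(s,\Sigma)$ with $\Sigma$ embedded and minimal form a second countable 1-manifold. By Sard's theorem, for almost every $s$ all these surfaces are nondegenerate. The nondegenerate surfaces lie on countably many smooth branches parametrized by $s$.

By Proposition 3.2, almost every $s$ therefore lies in one of countably many sets $J$, on each of which $\omega(\tilde g_s)$ is the area of a critical configuration belonging to a fixed branch or pair of branches. At a non-isolated point of $J$ where $\omega(\tilde g_s)$ is differentiable, its derivative equals the derivative of that area. ∎

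Apply the lemma to a smooth Ricci flow, use (3.2), and let $\varphi\to0$. We find that
$$\omega(M(t))+16\pi t\ \text{ is nondecreasing between surgery times.}\tag{3.4}$$

**Lemma 3.4.** *At a surgery time $T$,*
$$\limsup_{t\uparrow T}\omega(M(t))\le\max\{\omega(M(T)),\,C/\Lambda\}.$$

*Proof.* Let $M_+=M(T)$, and let $M_-=M(t)$ with $t<T$ close to $T$. After a change of metric with bi-Lipschitz constant $1+o(1)$, we may assume that both manifolds contain $W$ isometrically, and that still $R\ge c\Lambda$ on $M_-\setminus W$.

Deform the middle of each collar of $W$, in the same way in $M_-$ and $M_+$, in three stages.

1. Interpolate with a cutoff function to make a segment exactly cylindrical.
2. Stretch this segment to be very long.
3. Deform it through metrics $dz^2+\phi(z)^2g_{S^2}$, with $\phi$ slowly varying and no larger than the original radius, until it contains a cylindrical waist of arbitrarily small radius.

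Throughout, $R\ge\ell^{-2}/4$ on the collar. On each side of the deformed part there remains an unchanged buffer of length $C_1\ell$. Here $C_1$ is as large as we like if $\delta$ is small.

No critical configuration crosses a buffer. If one did, a stable piece of it would cross half of the buffer. For an index one surface this holds because the surface cannot be unstable in both halves. For a pair it holds because one of the two surfaces spans at least half the buffer. However, in a compact connected two-sided stable minimal surface with nonempty boundary, lying in a region where $R\ge\ell^{-2}/4$, every point is within $C\ell$ of the boundary [SY]. This is a contradiction for large $C_1$.

A critical configuration is connected. So one that meets a deformed part lies in the collar, and by (3.2) its area is at most $128\pi\ell^2$. These statements persist under small conformal perturbations. Lemma 3.3 now shows that $\max\{\omega,C\ell^2\}$ is constant during the deformation.

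Call the deformed manifolds $M'_\pm$, and let $a$ be the total area of the waists. Let $\tau$ be a character of level $b>2a$ on a component of $M'_-$. Cut this component along the waists. By additivity, some piece $X$ has $\tau(X)=1$. On any Riemannian three-sphere that contains $X$ isometrically,
$$A\mapsto\tau(A\cap X)$$
is a character of level $b-2a$.

If $X$ lies on the retained side of the waists, it is contained in $M'_+$. Otherwise $R\ge c\Lambda$ on $X$. Capping off its thin cylindrical ends then gives a three-sphere with $R\ge c\Lambda$, to which (3.3) applies. In either case
$$b-2a\le\max\{\omega(M'_+),C/\Lambda\}.$$
Let $a\to0$ and use $\ell^2\le1/\Lambda$. ∎

*Proof of Theorem E(a).* On a bounded time interval, $C/\Lambda\to0$ uniformly as $\delta\to0$. By (3.3), (3.4) and Lemma 3.4, for small $\delta$ we have
$$\omega(M(t))\ge\operatorname{MinA}(g)-16\pi t>0\qquad\text{for all }t\le T.\qquad∎$$

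## 4. An almost round component

We have no a priori noncollapsing. The following lemma will let us do without it. Its ray-by-ray proof is in the spirit of Petersen–Wei [PW].

**Lemma 4.1.** *There is $\xi>0$ with the following property. Let a closed connected three-manifold satisfy $\operatorname{Ric}\ge2-k$ for a continuous function $k\ge0$. Let $d\nu=e^{-f}dV$ be a smooth probability measure with*
$$\int(k^2+|\nabla f|^4)\,d\nu\le\xi.$$
*Then the diameter is at most $8$, and $\operatorname{osc}f\le1$.*

*Proof.* Use polar coordinates at a point. Along a ray with cut distance $l$, write the volume density as $y(r)^2$. Put $w=e^{-f/4}$ and $H=k^2+|\nabla f|^4$. The Riccati inequality gives
$$y''+y\le ky\quad\text{on }(0,l).$$
Call the ray *good* if $\int_0^lHw^4y^2\le3\xi\int_0^lw^4y^2$. The good rays carry $\nu$-measure at least $2/3$. So any two points are joined by good rays to a common third point. It suffices to show that a good ray has $l\le4$ and that $f$ oscillates by at most $1/2$ along it.

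By Fubini's theorem there is $r_0\in(0,l)$ such that the interval $J=(0,l)\cap(r_0-5,r_0+5)$ satisfies
$$\int_JHw^4y^2\le30\,\xi\,w(r_0)^4y(r_0)^2.$$
Multiply $w$ and $y$ by constants so that $w(r_0)=y(r_0)=1$. Let $I=(a,b)$ be the maximal subinterval of $J$ containing $r_0$ on which $w>1/2$. Then $\int_Iky\le C\sqrt\xi$.

The Green's function of $[a,r_0]$ is at most $r-a$. Since $y''\le ky$, on this interval we have
$$y(r)\ge\frac{r-a}{r_0-a}-C\sqrt\xi\,(r-a).$$
The same argument applies on $[r_0,b]$. Hence $y\ge\frac1{10}\operatorname{dist}(\cdot,\partial I)$ on $I$, and
$$\int_I|w'|\le\Big(\int_I|w'|^4y^2\Big)^{1/4}\Big(\int_Iy^{-2/3}\Big)^{3/4}\le C\xi^{1/4}.$$
For small $\xi$ it follows that $I=J$ and $\operatorname{osc}_Jf\le1/2$.

Suppose $J$ contains an interval $[r_1,r_1+4]$. Multiply $y''+y\le ky$ by $\psi=\sin(\pi(r-r_1)/4)$ and integrate by parts. This gives
$$\Big(1-\frac{\pi^2}{16}\Big)\int_{r_1}^{r_1+4}y\psi\le C\sqrt\xi,$$
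which contradicts the lower bound for $y$. So $|J|\le4$, and therefore $J=(0,l)$. ∎

**Proposition 4.2.** *For $\sigma>0$ there is $\varepsilon_0>0$ with the following property. Suppose a metric on $S^3$ has $R\ge6$ and survives to time $\frac14-\varepsilon$, where $0<\varepsilon\le\varepsilon_0$. Then for small $\delta$, some component of $M(1/16)$ can be identified with the unit sphere $(N,h)$ so that*
$$\|\bar g(1/16)-h\|_{C^2}\le\sigma,\qquad\int_NS\,dV_{g(1/16)}\le C\varepsilon,$$
*where $C$ is universal.*

*Proof.* *Step 1: an eigenvalue.* Let $\lambda(t)\ge\rho(t)$ be the lowest eigenvalue of $-2\Delta+R$ on $M(t)$; compare [P1, Li]. Let $\phi=e^{-f/2}$ be the normalized ground state on a component that realizes $\lambda$, and put $d\nu=\phi^2dV$. Then
$$\lambda=\tfrac12\int R\,d\nu+\tfrac12\int(R+|\nabla f|^2)\,d\nu .$$
Evolve $e^{-f}$ backward by the conjugate heat equation. The two integrals then have time derivatives $2\int|\operatorname{Ric}|^2d\nu$ and $2\int|\operatorname{Ric}+\nabla^2f|^2d\nu$. Since $\int\Delta f\,d\nu=\int|\nabla f|^2d\nu$, for almost every $t$ we get
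$$D:=\lambda'-\tfrac23\lambda^2\ge\int\Big(\big|\operatorname{Ric}-\tfrac\lambda3g\big|^2+\big|\operatorname{Ric}+\nabla^2f-\tfrac\lambda3g\big|^2\Big)d\nu.\tag{4.1}$$

*Step 2: surgeries are negligible.* Put $T'=\frac14-2\varepsilon$. For $t\le T'$, survival and the maximum principle give $\min R(t)\le3/(2\varepsilon)$. By (F1), $M(t)$ contains a ball of definite radius and bounded curvature. A cutoff function and volume comparison then bound $\lambda(t)$ independently of $\delta$.

At a surgery time $T\le T'$ we use an Agmon estimate, as in [KL, §93]. Let $\lambda$ and $\phi$ refer to $M(T)$. With $c$ and $C$ as in (F2), put
$$\chi=\max\Big\{1,\ \frac{\min(R,c\ell^{-2})}{C\Lambda}\Big\}^2$$
on the capped horns, and $\chi=1$ elsewhere. This function is Lipschitz, and $|\nabla\chi|\le\frac14\chi\sqrt R$. Testing the eigenvalue equation with $\chi^2\phi$ gives
$$\int(R-\lambda)\chi^2\phi^2\le2\int|\nabla\chi|^2\phi^2\le\tfrac18\int R\chi^2\phi^2.$$
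For small $\delta$ we have $\lambda\le R/8$ wherever $\chi>1$. Hence $\int R\chi^2\phi^2\le2\lambda$. On the union $Y$ of the collars and caps, this yields
$$\ell^{-2}\int_Y\phi^2\le C\lambda(\ell^2\Lambda)^4.$$

Let $\psi$ be a cutoff function supported in $W$, equal to 1 off $Y$, with $|\nabla\psi|\le C/\ell$. The Rayleigh quotient of $\psi\phi$ is $\lambda+2\int|\nabla\psi|^2\phi^2\big/\int\psi^2\phi^2$. This function is also a test function just before time $T$. Therefore
$$\limsup_{t\uparrow T}\lambda(t)\le\lambda(T)\big(1+C(\ell^2\Lambda)^4\big).$$
Now $(\ell^2\Lambda)^4\le\delta^2r(T')^{-3}\ell^3$. Volume decreases along the flow, so the sum of $\ell^3$ over all cuts is at most $\operatorname{vol}(g)$. Discarding components does not decrease $\lambda$. Thus for small $\delta$, the upward jumps of $1/\lambda$ on $[0,T']$ total at most $\varepsilon$.

*Step 3: a good time.* We have $(1/\lambda)'=-\frac23-D/\lambda^2$ and $1/\rho(t)=\frac23(\frac14-t)$. Integrating from $t$ to $T'$ gives
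$$\frac1{\rho(t)}-\frac1{\lambda(t)}+\int_t^{T'}\frac D{\lambda^2}\le3\varepsilon .$$
Hence there is a regular time $s\le1/32$ at which (4.1) holds, $\lambda-\rho\le C\varepsilon$, and $D\le C\varepsilon$. Integration by parts gives
$$\int|\nabla f|^4d\nu=\int\operatorname{div}(|\nabla f|^2\nabla f)\,d\nu\le4\int|\nabla f|^2|\nabla^2f|\,d\nu,$$
so $\int|\nabla f|^4d\nu\le16\int|\nabla^2f|^2d\nu$. Also $\int S\,d\nu\le\lambda-\rho$. On the component $N$ that realizes $\lambda(s)$, we conclude that
$$\int\big(S+|E|^2+|\nabla f|^4\big)d\nu\le C\varepsilon.$$
Apply Lemma 4.1 with $k=|E|$. Writing $\|\cdot\|_p$ for volume-normalized norms, at time $s$ we obtain
$$\operatorname{diam}N\le8,\qquad\|E\|_2^2+\|S\|_1\le C\varepsilon.$$

*Step 4: smoothing.* We argue as in [DPW]. Gallot's theorem [Ga] applies to manifolds of bounded diameter on which the negative part of $\operatorname{Ric}$ is small in normalized $L^{7/4}$. It gives the Sobolev inequality of dimension $7/2$:
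$$\|v\|_{14/3}\le C(\|\nabla v\|_2+\|v\|_2).$$

Run the smooth Ricci flow from $(N,g(s))$. Consider times $t\le1/16$ up to which $\bar g(t)$ stays within a factor 2 of $\bar g(s)$ and $\|E\|_2\le1$. The Sobolev inequality persists on this interval. By (2.1),
$$(\partial_t-\Delta)|E|\le C(1+|E|)\,|E|.$$
The potential is bounded in $L^2$, and $2>7/4$. So the energy estimate and Moser iteration give
$$\|E(t)\|_2\le C\sqrt\varepsilon,\qquad\|E(t)\|_\infty\le C\sqrt\varepsilon\,(t-s)^{-7/8}.$$
The last bound is integrable in time. For small $\varepsilon$ both assumptions therefore improve, and the smooth flow exists up to time $1/16$. By (F2), surgery does not touch it.

At time $1/16$, the sectional curvatures of $\bar g$ are $1+O(\sqrt\varepsilon)$. Since $N$ is simply connected, Klingenberg's estimate bounds the injectivity radius from below. Shi's estimates and Cheeger–Gromov compactness now give the $C^2$ closeness. Finally,
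$$\frac d{dt}\int S\,dV=\int\Big(2|E|^2+\big(\tfrac\rho3-S\big)S\Big)dV\le\int(2|E|^2+3S)\,dV,$$
which gives the bound on $\int S$. ∎

## 5. Back to time zero

In this section $R_g\ge6\kappa$. If $\kappa=1$, we consider only times $t\le1/16$. In both cases $|\rho|\le2/t$.

We first record a local monotonicity inequality. Let $U\times[t',t]$ be a region untouched by surgery. Let $\chi:U\to[0,1]$ be smooth with compact support. Suppose that on this region
$$|\Delta\chi|\le\beta,\qquad S+|\rho|\le b,$$
and that $\beta(t-t')<1$. The function $\psi=(\chi-\beta(t-s))_+$ satisfies $(\partial_s+\Delta)\psi\ge0$ weakly. So (2.1) gives
$$\frac d{ds}\int S\psi\,dV\ge\int\big(2|E|^2-bS\big)\psi\,dV.$$
Integrating, we obtain
$$\int_{\{\chi=1\}}S\,dV_{g(t')}+\int_{t'}^t\!\int_{\{\chi=1\}}|E|^2\,dV\,ds\le\frac{e^{b(t-t')}}{1-\beta(t-t')}\int_US\,dV_{g(t)}.\tag{5.1}$$

**Lemma 5.1.** *For $K\ge1$ there are $q\in(\frac12,1)$ and constants $C,C_j$ with the following property. Suppose that on $B=B_{g(t)}(x,\sqrt t/2)$ we have $|E|\le K/t$, and that $\operatorname{vol}B\ge t^{3/2}/K$. Then the worldline of $x$ extends back to time $qt$, and for $s\in[qt,t]$,*
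$$|\nabla^j\mathrm{Rm}|(x,s)\le C_jt^{-1-j/2},\qquad t^2|E|^2(x,s)\le\frac C{\sqrt t}\int_BS\,dV_{g(t)}.$$

*Proof.* By volume comparison, (F3) applies with $r_0$ a small fixed multiple of $\sqrt t$. With the pinching estimate, it gives a backward parabolic neighborhood of size comparable to $\sqrt t$. This neighborhood is untouched by surgery, is noncollapsed, and has $|\mathrm{Rm}|\le C/t$. Shi's estimates give the derivative bounds.

On a smaller neighborhood, apply (5.1) with a standard cutoff function, with $\beta,b\le C/t$, and with $t-t'$ a small fixed multiple of $t$. This gives
$$\iint|E|^2\le C\int_BS\,dV_{g(t)}$$
there. By (2.1), $(\partial_s-\Delta)|E|^2\le Ct^{-1}|E|^2$. If $q$ is close enough to 1, the parabolic mean value inequality gives $|E|^2(x,s)\le Ct^{-5/2}\iint|E|^2$. ∎

**Theorem 5.2.** *Let $(N,h)$ be a closed three-manifold of constant curvature $\kappa=\pm1$, and let $\alpha,\eta\in(0,1]$. There are $\sigma>0$ and $C$ with the following property. Let $R_g\ge6\kappa$ and $m>0$. Suppose that for some $t_0\in[\frac1{32},\frac1{16}]$, a component of $M(t_0)$ is identified with $N$ so that*
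$$\|\bar g(t_0)-h\|_{C^2}\le\sigma,\qquad\int_NS\,dV_{g(t_0)}\le m .$$
*Then conclusion (i) of Theorem A holds with $m$ in place of $\varepsilon$.*

*Proof.* We identify points of $N$ with their worldlines. Balls and distances refer to $h$ unless stated otherwise. Take $q$ from Lemma 5.1, for a suitable $K=K(N)$. Put $t_k=q^kt_0$ and $r_k=\sqrt{t_k}$. For constants $C_*$ and $H$ to be chosen, define
$$r_*=\frac{C_*m}{\sigma^2},\qquad w_k=\min\Big\{\frac{r_*}{r_k},\Big(\frac{r_k}{r_*}\Big)^{\alpha/3}\Big\}.$$
Whatever the value of $r_*$, we have $\sum_k\sqrt{w_k}\le C(\alpha,q)$.

*The induction.* We construct open sets $N=U_0\supset U_1\supset\cdots$ such that the worldlines of $U_k$ exist on $[t_k,t_0]$ and satisfy
$$|E|\le\frac{C\sigma\sqrt{w_j}}{t},\qquad|\nabla\mathrm{Rm}|\le Ct^{-3/2}\qquad\text{for }t\in[t_{j+1},t_j],\ j<k.\tag{5.2}$$
Here $C$ comes from Lemma 5.1. Integrate (5.2) in time. If $\sigma$ is small in terms of $\alpha,\eta$ and $N$, then on $U_k\times[t_k,t_0]$ we get
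$$|\bar g-h|_h\le\eta,\qquad\tfrac12h\le g(t)\le2h,\qquad|E|\le\frac1t,\qquad|\nabla^{g(t)}-\nabla^h|\le\frac C{\sqrt t}.\tag{5.3}$$

Given $U_k$, let $\mu_k$ be the measure $S\,dV_{g(t_k)}$ on $U_k$, extended by zero to $N$. Define
$$X_k=\{x:\mu_k(B(x,r_k))>\sigma^2w_kr_k\},\qquad Y_k=X_k\cup(N\setminus U_k),$$
$$U_k'=\{x:d(x,Y_k)>r_k\},\qquad U_{k+1}=\{x:d(x,Y_k)>Hr_k\}.$$
For $x\in U'_k$, (5.3) gives
$$B(x,r_k/3)\subset B_{g(t_k)}(x,r_k/2)\subset B(x,r_k)\subset U_k .$$
So Lemma 5.1 applies at $(x,t_k)$. Since $x\notin X_k$, it gives (5.2) for $j=k$ on all of $U'_k$. This completes the induction.

*The total mass of $\mu_k$.* Mollify a function of $d(\cdot,Y_k)$ at a scale comparable to $r_k$. This gives a cutoff function $\chi$, supported in $U_k'$ and equal to 1 on $U_{k+1}$, with
$$r_k|\nabla\chi|+r_k^2|\nabla_h^2\chi|\le C/H.$$
By (5.3), $|\Delta_{g(t)}\chi|\le C/(Ht_k)$ for $t\in[t_{k+1},t_k]$. Thus (5.1) gives
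$$\mu_{k+1}(N)\le\exp\big(C/H+C\sigma\sqrt{w_k}+Ct_k\big)\,\mu_k(N).\tag{5.4}$$
If $Y_k=\emptyset$, we may take $\chi=1$, and the term $C/H$ is absent.

Choose $C_*\ge\exp\sum_k(C\sqrt{w_k}+Ct_k)$; this can be done independently of $r_*$. As long as $r_k\ge r_*$, induction gives $U_k=N$ and
$$\mu_k(N)\le C_*m=\sigma^2w_kr_k,$$
so that $X_k=\emptyset$. Choose $H$ so large that $e^{C/H}\le q^{-\alpha/6}$. For $r_k<r_*$, (5.4) then gives
$$\mu_k(N)\le C_*m\,(r_*/r_k)^{\alpha/3}.$$

*Counting balls.* Let $r_k<r_*$. A maximal disjoint family of balls $B(x,r_k)$ with centers in $X_k$ has cardinality
$$n_k\le\frac{\mu_k(N)}{\sigma^2w_kr_k}\le\Big(\frac{r_*}{r_k}\Big)^{1+2\alpha/3}.$$
The doubled balls cover $X_k$. Enlarge them to closed balls of radius $2r_k+H\sum_{j\ge k}r_j\le Cr_k$, and let $Z$ be the union of these balls over all $k$. Then $N\setminus Z\subset\bigcap_kU_k$. The sum of the $(1+\alpha)$-th powers of the radii is at most
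$$C\sum_kn_kr_k^{1+\alpha}\le Cr_*^{1+\alpha}\sum_{r_k<r_*}\Big(\frac{r_k}{r_*}\Big)^{\alpha/3}\le Cm^{1+\alpha}.$$

The flow is smooth near $t=0$. So for large $k$ we have $\mu_k(B(x,r_k))\le C(g)r_k^3$, and $X_k$ is empty. Thus there are only finitely many balls.

The worldlines of $N\setminus Z$ reach time zero. They define a smooth embedding $\Phi:N\setminus Z\to M$, and $|\Phi^*g-h|_h\le\eta$ by (5.3). ∎

## 6. Proofs of the stability theorems

### Conclusion (i)

In Theorem E(b), conclusion (i) follows from Proposition 4.2 and Theorem 5.2. Together with Theorem E(a), this gives Theorem A(i).

For Theorem D, put $\bar V(t)=(1+4t)^{-3/2}\operatorname{vol}M(t)$. This function does not increase at surgeries, and between them
$$\bar V'=-(1+4t)^{-3/2}\int S\,dV.$$
By (F4), its limit is at least $\operatorname{vol}(h)$. Hence
$$\int_0^\infty(1+4t)^{-3/2}\int_{M(t)}S\,dV\,dt\le\varepsilon.$$

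Let $\sigma$ be as in Theorem 5.2. Call a time $t$ *good* if some component of $M(t)$ can be identified with $N$ so that $\|\bar g(t)-h\|_{C^2}\le\sigma$. At a good time $t\ge1/32$, Lemma 5.1 applies at every point of that component, with $K$ and $q$ depending only on $N$. By the integral bound, for each $t_*\ge1/32$ there is $t\in[t_*,q^{-1/2}t_*]$ with
$$t^{-1/2}\int_{M(t)}S\,dV\le C\varepsilon.\tag{6.1}$$

Suppose that all times in $[t_*,\infty)$ are good, and apply Lemma 5.1 at this time $t$. For $s\in[qt,t]$, the metric $\bar g(s)$ on the component is uniformly bi-Lipschitz to $h$ and has bounded curvature derivatives. It also satisfies $|\operatorname{Ric}+2\bar g|\le C\sqrt\varepsilon$. By Cheeger–Gromov compactness and Mostow rigidity, $s$ is good if $\varepsilon$ is small in terms of $\sigma$ and $N$. So all times in $[q^{1/2}t_*,\infty)$ are good.

All large times are good by (F4). Iterating, we see that all $t\ge1/32$ are good. Take $t_*=1/32$ in (6.1) and apply Theorem 5.2. ∎

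### Conclusion (ii)

Apply (i) with $\alpha=1$ and a much smaller $\eta$. Put $a=\sum r_i^2\le C\varepsilon^2$. If $Z$ is empty there is nothing to prove. Let $Z'$ be the union of the doubled balls. We work in $(N,h)$. Fix a small $\xi>0$; constants $C_\xi$ may depend on it.

Consider pairs of points at distance at most $\sqrt\xi$ whose connecting segment meets a given ball of radius $r$. By invariance of the Liouville measure, these pairs have measure at most $Cr^2$. Fix a finite $\xi/2$-net, and choose one point at random in the $\xi/2$-ball about each of its points. For small $a$, with positive probability this gives a $\xi$-dense set $V\subset N\setminus Z'$ with two properties.

- Every segment of length at most $\sqrt\xi$ between points of $V$ misses $Z'$. Call these the *short segments*.
- Outside a set $Y$ of volume at most $C_\xi a$, every point is joined to $V$ by a segment of length at most $\xi$ that misses $Z'$.

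Let $u$ be the length distance to $V$ in $N\setminus Z$, truncated at $4\xi$. Then $u\le\xi$ off $Y$. Choose a smooth function $\tilde u$ on $N\setminus Z$ with $|\tilde u-u|<\xi/2$ and $|\nabla\tilde u|\le2$. By the coarea formula, some regular level $\{\tilde u=s\}$ with $2\xi<s<3\xi$ has area at most $C_\xi a$.

Take $\{\tilde u\le s\}\setminus\operatorname{int}Z'$, put the spheres in general position, and round the corners. We obtain a compact smooth domain $\Omega_0\subset N\setminus Z$ on which $u<4\xi$, with
$$|\partial\Omega_0|+\operatorname{vol}(N\setminus\Omega_0)\le C_\xi a .$$

In each component of $\Omega_0$, choose a finite set that is $\xi$-dense for the length metric of that component. Join each of these points to $V$ by a path of length less than $4\xi$ in $N\setminus Z$. Add to $\Omega_0$ very thin tubes around these paths and around the short segments, and smooth the result. This gives a domain $\Omega_1\subset N\setminus Z$ satisfying the same area and volume bounds.

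Every point of $\Omega_1$ is within $C\sqrt\xi$ of $V$ in the length metric of $\Omega_1$. Given $v,v'\in V$, divide a minimizing geodesic between them into at most $C/\sqrt\xi$ pieces of length at most $\sqrt\xi/2$. Move each division point to a nearest point of $V$. This gives a chain of short segments of total length at most $d_h(v,v')+C\sqrt\xi$. Therefore
$$d_h\le d_{\Omega_1}\le d_h+C\sqrt\xi\quad\text{on }\Omega_1,$$
with $C$ depending only on $N$.

For small $\xi$, the domain $\Omega=\Phi(\Omega_1)$ satisfies the area, volume and Gromov–Hausdorff claims. For the intrinsic flat claim we use the estimate of Lakzian and Sormani [LS, Theorem 4.6]. It says that two manifolds are intrinsic flat close if they share a region of bounded volume, diameter and boundary area, with complements of small volume, on which both the metric tensors and the distance functions are uniformly close. We have just verified these conditions for $\Omega$ and $N$. This completes the proofs of Theorems A, D and E. ∎

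### Proof of Corollary B

If $\operatorname{Ric}>0$ and the Simon–Smith width is at least $4\pi-\varepsilon$, then the smooth Ricci flow exists on $[0,\frac14-\frac\varepsilon{16\pi})$ by [MN1]; see [BM, §3]. So Theorem E(b) applies in both cases of the corollary.

Take a sequence with $\varepsilon\to0$. By (ii), there are domains $\Omega$ that converge to the unit sphere, with $|\partial\Omega|\to0$. Fix $p\in\Omega$.

Apply the segment inequality [CC] to $s^{-1}\mathbf 1_{\{d(\cdot,\partial\Omega)<s\}}$ and let $s\to0$. It shows that the pairs of points in $B_g(p,10)$ whose minimizing geodesic meets $\partial\Omega$ have measure at most $C|\partial\Omega|\to0$. Hence any two subsets of $B_g(p,10)$ of definite volume are eventually joined by a minimizing geodesic that avoids $\partial\Omega$.

By volume comparison, a ball of fixed small radius centered in $B_g(p,9)$ has definite volume. It is therefore joined to $\Omega$ without crossing $\partial\Omega$, so it meets $\Omega$. Since $\Omega\subset B_g(p,4)$ and $M$ is connected, $\Omega$ is $o(1)$-dense in $M$.

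By the construction of $\Omega$, its intrinsic balls of fixed radius also have definite volume. Any two of them are therefore joined by a $g$-minimizing geodesic that stays in $\Omega$. Thus $d_g=d_\Omega+o(1)$ on $\Omega$, and $M$ converges to the unit sphere. ∎

## 7. Proof of Theorem C

The metrics are the drawstrings of Kazaras and Xu. What we add is the sharp bound on MinA.

Write the round metric as $dr^2+\sin^2r\,d\theta^2+\cos^2r\,d\varphi^2$, with $0\le r\le\pi/2$. Apply [KX, Theorem 2.4] to the great circle $\{r=0\}$. It gives smooth metrics
$$g_j=e^{-2u}\big(dr^2+v^2\sin^2r\,d\theta^2\big)+e^{2u}\cos^2r\,d\varphi^2,$$
where $u$ and $v$ depend only on $r$ and $j$. These metrics are round for $r\ge1/j$, have bounded volume, and satisfy
$$R\ge6-\tfrac1j,\qquad u\le0,\qquad u(0)=-j,\qquad 1-\tfrac1j\le v\le1,\qquad\int_0^{1/j}e^{-u}dr\to0.$$
Two consequences are immediate. First, the $g_j$-area of any surface is at least $1-1/j$ times its round area. Second,
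$$d_{g_j}(x,y)\le r(x)+r(y)+o(1).\tag{7.1}$$
In particular the diameters are bounded.

*There are no stable minimal surfaces for large $j$.* A connected stable embedded minimal surface $\Sigma$ would be a sphere of area at most $8\pi/(6-1/j)$.

Suppose that $\Sigma$ misses the circle $\{r=\pi/2\}$. Then $\varphi$ lifts to a real function on $\Sigma$. The open discs $\{\varphi=\text{const}\}$ are totally geodesic, by reflection symmetry. At a maximum of $\varphi$, the strong maximum principle forces $\Sigma$ to lie in one of these discs, which is impossible.

So $\Sigma$ contains a point $p$ with $r(p)=\pi/2$. The ball of radius $s_0=\pi/2-1/j$ about $p$ is round. Let $s$ be the distance to $p$. In this ball, the vector field
$$\frac{\cos s-\cos s_0}{\sin s}\,\partial_s$$
has divergence at least $-1$ along every plane, and it vanishes on the boundary. The divergence theorem on $\Sigma\setminus\{p\}$ gives $|\Sigma|\ge2\pi(1-\cos s_0)$. This tends to $2\pi>4\pi/3$, a contradiction.

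*The bound on MinA.* Let $\Sigma$ be a connected embedded minimal surface, and let $D$ be one of its sides. Since $\Sigma$ is unstable, pushing it into $D$ along the first eigenfunction decreases its area and produces a strictly mean convex domain $D'\subset D$.

Run the proof of Lemma 3.1 among subsets of $D'$, starting from $D'$. By strict mean convexity, the resulting local minimizer stays away from $\partial D'$. Its boundary is thus a stable minimal surface, so the minimizer is empty.

Do the same on the other side of $\Sigma$. We obtain chains from $\emptyset$ to $S^3$ with arbitrarily small steps and with $g_j$-perimeter at most $|\Sigma|$. Some member of such a chain almost bisects the round volume. The isoperimetric inequality on the round sphere gives $|\Sigma|\ge4\pi(1-1/j)$. Thus the $g_j$ satisfy all the hypotheses of the conjecture.

*There is no convergence.* Suppose that a subsequence converges to the unit sphere in either sense. Then every finite subset of the sphere is a limit, with its distances, of subsets of $(S^3,g_j)$. For intrinsic flat convergence, this follows from the common embedding theorem [SW, Theorem 4.2] and lower semicontinuity of mass.

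Apply this to the eight points $\pm e_1,\dots,\pm e_4$. Each is at distance $\pi$ from another of them. By (7.1), the approximating points all approach the circle $\{r=\pi/2\}$, which has length $2\pi$. Such a circle cannot contain eight points at mutual distances at least $\pi/2$. ∎
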